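\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Giant vortices and the second critical field]{Giant vortices and symmetry breaking at the second critical field of a superconducting disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider global minimizers of the magnetic Ginzburg-Landau energy of a type II superconductor in a disc whose radius $R$ is large compared with the coherence length. The model has two further parameters: the Ginzburg-Landau parameter $\kappa>1/\sqrt2$, which need not be large, and the applied field $b$, measured in units of the bulk critical field $H_{c_2}$. We prove that for $b\geq 1+CR^{-2}$ every minimizer is exactly radial: it is either the normal state or a {\it giant vortex}, with a single zero at the centre. For $b_0\le b\le 1-CR^{-2}$, where $b_0$ is any fixed field above the thermodynamic critical field, no minimizer is radial. In the customary large $\kappa$ scaling the symmetry changes at $H=\kappa+O(\kappa^{-2})$. This justifies the giant vortex description of surface superconductivity, and identifies $H_{c_2}$ as a symmetry breaking transition of a finite sample.
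\end{abstract}

\maketitle

\section{Introduction}

A long cylinder of type II superconductor in an axial magnetic field loses its superconductivity in two stages. At the second critical field $H_{c_2}$ the vortex lattice disappears from the bulk, but a superconducting sheath survives along the boundary up to the third critical field $H_{c_3}$ \cite{SG}. When the cross section is circular, physicists describe the sheath as a giant vortex, that is, a rotationally symmetric state whose whole vorticity sits on the axis \cite{FP,SPD}. Taking the coherence length as the unit, the energy is
\begin{equation}\label{energy}
E(u,A)=\int_D|\nabla_Au|^2-|u|^2+\frac12|u|^4+\kappa^2(\curl A-b)^2,\qquad \nabla_A=\nabla-iA,
\end{equation}
where $D=\{|x|<R\}\subset\R^2$, $u\in H^1(D,\mathbb C)$ and $A\in H^1(D,\R^2)$. The value $b=1$ corresponds to $H_{c_2}$, and $b=1/(\sqrt2\kappa)$ to the thermodynamic critical field. Throughout the paper we fix two numbers $\kappa_0$, $b_0$ and assume that
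\begin{equation}\label{hyp}
\kappa\ge\kappa_0,\qquad b\ge b_0,\qquad 0<\frac1{\sqrt2\,\kappa_0}<b_0<1 .
\end{equation}
Unless stated otherwise, the positive constants $c$, $C$, $R_0$, and the meaning of ``$R$ large'', depend only on $\kappa_0$ and $b_0$.

The Euler-Lagrange equations of $E$ are
\begin{equation}\label{GL}
-\nabla_A^2u=(1-|u|^2)u,\qquad -\kappa^2\nabla^\perp\curl A=\im(\bar u\nabla_Au)\qquad\text{in }D,
\end{equation}
with $\nu\cdot\nabla_Au=0$ and $\curl A=b$ on $\partial D$. The energy is invariant under rotations and under the gauge transformations $(u,A)\mapsto(ue^{i\phi},A+\nabla\phi)$. We call a configuration {\it radial} if it is gauge equivalent to
\begin{equation}\label{radial}
u=f(r)e^{in\theta},\qquad A=\alpha(r)e_\theta,\qquad f\ge0,\quad n\in\mathbb Z .
\end{equation}
The normal state $f=0$, $\alpha=br/2$ is radial and has zero energy. A radial solution with $n\ge1$ and $f>0$ on $(0,R]$ is a giant vortex of degree $n$. We denote by $e(n)\le0$ the minimum of $E$ over \eqref{radial} for given $n$, and set
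\[
e_*=\inf_{n\in\mathbb Z}e(n),\qquad\omega=\frac1{R^2+\kappa^2R}.
\]

Our purpose is to decide for which fields the global minimizers of $E$ are radial. We first describe the best radial configurations.

\begin{theorem}\label{th1}
There is $c_1>0$ such that, if $R\geq R_0$, $b\ge1-c_1$ and $e_*<0$, then every configuration \eqref{radial} of energy $e_*$ is a giant vortex with the following properties:
\begin{itemize}
\item[(i)] $f(r)\le Cf(R)e^{-(R-r)^2/32}$ on $[0,R]$.
\item[(ii)] The induction $B=\curl A$ satisfies $|B(0)-b|\le C\omega$.
\item[(iii)] $|n-\frac12bR^2|\le CR$.
\end{itemize}
\end{theorem}

Thus a giant vortex encloses a large region in which $u$ is almost zero and the induction is almost $b$. This region is unstable when the induction falls below $1$.

\begin{theorem}\label{th2}
If $R\ge R_0$ and $b_0\le b\le1-C(\omega+e^{-R^2/64})$, then no global minimizer of $E$ is radial.
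\end{theorem}

Our main result is that on the other side of $b=1$ the symmetry is exact.

\begin{theorem}\label{th3}
If $R\ge R_0$ and $b\ge1+C\omega$, then every global minimizer of $E$ is radial. More precisely:
\begin{itemize}
\item[(i)] If $e_*<0$, every global minimizer is a giant vortex as in Theorem \ref{th1}, and it is determined by its degree up to a gauge transformation.
\item[(ii)] If $e_*=0$, the normal state is the only global minimizer up to a gauge transformation.
\end{itemize}
\end{theorem}

There is no upper restriction on $b$ in Theorem \ref{th3}, so it covers the surface superconductivity regime up to and beyond $H_{c_3}$. It applies both to a given type II material in a large sample and to the limit $\kappa\to\infty$. In the latter case one usually works in the unit disc with the functional
\[
\int|(\nabla-i\kappa HA)\psi|^2-\kappa^2|\psi|^2+\frac{\kappa^2}2|\psi|^4+\kappa^2H^2(\curl A-1)^2,
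\]
which is \eqref{energy} with $R=\kappa$ and $b=H/\kappa$. For any $b_0\in(0,1)$ and all large $\kappa$ we obtain:
\[
\begin{array}{ll}
\text{all minimizers are radial}&\text{if }H\ge\kappa+C\kappa^{-2},\\[2pt]
\text{no minimizer is radial}&\text{if }b_0\kappa\le H\le\kappa-C\kappa^{-2}.
\end{array}
\]
We do not claim that the symmetry changes only once inside the remaining window.

The surface regime has been studied extensively for $\kappa\to\infty$ (see \cite{FH} and the references therein). In a disc, Bauman, Phillips and Tang \cite{BPT} constructed stable radial solutions bifurcating from the normal state. Pan \cite{Pan} obtained the leading order of the energy between $H_{c_2}$ and $H_{c_3}$ and conjectured that the sheath has a one dimensional profile. After a partial result of Almog and Helffer \cite{AH}, Correggi and Rougerie \cite{CR1,CR2} proved that the energy and the modulus of minimizers are asymptotically those of this profile, and estimated the winding number on the boundary. These are the closest earlier results. Being asymptotic, they do not locate the zeros of a minimizer, whose total degree is of order $\kappa^2$ and which lie where the modulus is exponentially small. To our knowledge it has remained open whether the minimizers are actually giant vortices. Likewise, $H_{c_2}$ has been identified only through asymptotic properties: the decay of minimizers away from the boundary \cite{Pan,Al}, and the bulk energy \cite{SS1}, which becomes comparable to the surface energy when $\kappa-H$ is of order $\sqrt\kappa$ \cite{FK}. Exact radial symmetry was recently proved for the problem without magnetic field and with the degree one Dirichlet datum \cite{CLWY,IN}. In our problem the degree is large and is not prescribed.

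Our method comes from the work of Clerc, Kowalczyk and Smyrnelis \cite{CKS} on a forced Ginzburg-Landau model of nematic liquid crystals. There the symmetry is broken by a vortex which hides where the order parameter is small. It is restored for strong forcing because the energy, expanded exactly around a solution, is the sum of a Schr\"odinger quadratic form and a perfect square, and the forcing makes the form positive (see the proof of Theorem 1.3 (ii) in \cite{CKS}). We use the same expansion around a giant vortex, with the applied field in the role of the forcing. Three difficulties arise.

First, the quadratic form has to be controlled all the way down to the threshold. We divide by the giant vortex, following Lassoued and Mironescu \cite{LM}, and compare a primitive of its current with its density, as in \cite{AJR,CR1}. For the one dimensional profile in a prescribed field this comparison is the key inequality of \cite{CR1}. Lemma \ref{cost}, which rests on the identity of Bogomolny \cite{Bo}, gives an exact version for the coupled system under the condition $B(0)\ge1$. Second, the magnetic field is itself an unknown. Its variations are absorbed by the perfect square, and this works precisely when $\kappa>1/\sqrt2$. Third, since the degree is an integer, the sheath carries a small net current, and the form may have negative directions. Here the square is used again: it forces a minimizer to have a well defined winding number in the sheath, and we then expand a second time around the giant vortex of that degree.

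In the next section we establish the properties of radial minimizers, and in Section \ref{proofs} we prove the three theorems.

\section{General results for radial minimizers}

It is classical that $E$ has global minimizers, and that in the Coulomb gauge ($\Div A=0$ in $D$, $A\cdot\nu=0$ on $\partial D$) they are smooth solutions of \eqref{GL}; see \cite[Chapter 3]{SS2}. In the same way each $e(n)$ is attained by a smooth solution of the form \eqref{radial}. We fix an arbitrary such minimizer $(u_n,A_n)$ and write
\[
q=\alpha-\frac nr,\qquad B=\frac{(rq)'}r,\qquad\rho=f(R),\qquad w=f'+qf .
\]
The equations become
\begin{equation}\label{ode}
f''+\frac{f'}r=(q^2-1+f^2)f,\qquad\kappa^2B'=qf^2,\qquad f'(R)=0,\qquad B(R)=b .
\end{equation}
By the maximum principle, either $f\equiv0$, or $0<f\le1$ on $(0,R]$. In the latter case $rf'/f\to|n|$ as $r\to0$. Integrals without indication are taken over $D$ with respect to area. Multiplying the first equation by $f$ gives
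\begin{equation}\label{virial}
\int f'^2+q^2f^2+f^4=\int f^2,\qquad e(n)=\kappa^2\int(B-b)^2-\frac12\int f^4\le0 .
\end{equation}
From \eqref{ode} we also get $w'=(q-\frac1r)w+(B-1+f^2)f$, and hence the Bogomolny identity
\begin{equation}\label{bog}
\frac1r(rfw)'=w^2+(B-1+f^2)f^2,\qquad\lim_{r\to0}rfw=0 .
\end{equation}

\begin{lemma}\label{mass}
For every $n$ we have $\int f^2+\kappa^2\int(B-b)^2\le CR$. As a consequence $e_*\ge-CR$, and the infimum $e_*$ is attained.
\end{lemma}

\begin{proof}
Let $U=\{x\in D:|q|<2\}$. By \eqref{virial},
\[
\int f^2\le\tfrac43|U|,\qquad 2\kappa^2\int(B-b)^2\le\int f^4\le|U| .
\]
Let $\bar q=\max(-2,\min(q,2))$. Then $(r\bar q)'=rB$ on $U$ and $|(r\bar q)'|=2$ almost everywhere outside $U$. Since $R|\bar q(R)|\le 2R$, it follows that $\int_UB\le8\pi R$. Therefore
\[
\kappa_0^2\big(b^2|U|-16\pi bR\big)\le\kappa_0^2\int_U(B-b)^2\le\tfrac12|U| ,
\]
and \eqref{hyp} gives $|U|\le CR$, uniformly in $b\ge b_0$. Finally, if $e(n)<0$ then $U\ne\emptyset$, so $|n|\le2R+\frac1{2\pi}\int|B|$. This leaves finitely many $n$.
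\end{proof}

\begin{lemma}\label{test}
There is $c_0>0$ such that $e_*\le-c_0R$ when $|b-1|\le c_0$ and $R$ is large.
\end{lemma}

\begin{proof}
For $\phi=e^{-t^2/2}$ we have $\int_0^\infty\big(\phi'^2+(\frac12-t)^2\phi^2-\phi^2\big)\dd t=\frac{\sqrt\pi}8-\frac12<0$. Cutting off and multiplying by a small constant, we find $\phi\in C_c^\infty([0,\infty))$ for which the integral remains negative after adding $\frac12\phi^4$ to the integrand. Take $f(r)=\phi(R-r)$, $\alpha=br/2$, and let $n$ be the integer part of $\frac12(bR^2-R)$. Then $q(R-t)=\frac12-bt+O(1/R)$ on the support of $\phi$, and the claim follows.
\end{proof}

Next we show that radial minimizers of low energy live at the boundary.

\begin{lemma}\label{edge}
There are constants $c_1,\ell\in(0,\frac12]$ and $L\ge16$ with the following property. If $R$ is large, $b\ge1-c_1$ and $e(n)\le\frac12e_*<0$, then $n\ge1$, $b\le C$, and
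\begin{itemize}
\item[(i)] $rq\le-\frac18R(R-r)$ and $f'\ge\frac1{16}(R-r)f$ on $(0,R-L]$,
\item[(ii)] $|q|\le C$ and $c\rho\le f\le C\rho$ on $[R-L,R]$,
\item[(iii)] $w\ge c\rho$ on $[R-2\ell,R]$.
\end{itemize}
In particular
\begin{gather}
\int f'^2+(1+q^2)f^2\le C\rho^2R,\qquad c\rho^4R\le\int f^4\le C\rho^4R,\label{norms}\\
R(1+R-r)\le Cr(1+|q(r)|),\qquad\int_0^rf(s)^2s\dd s\le Crf(r)^2\qquad\text{for }0<r\le R.\label{weights}
\end{gather}
\end{lemma}

\begin{proof}
Let $T=q(R)$. By \eqref{virial}, $|\int(B-b)f^2|\le\frac1{\sqrt2\kappa}\int f^4$. Integrating \eqref{bog} we thus obtain
\[
2\pi RT\rho^2\ge(b-1)\int f^2+\Big(1-\frac1{\sqrt2\kappa_0}\Big)\int f^4 .
\]
If $|b-1|\le c_0$, then $\int f^4\ge-2e(n)\ge c_0R\geq c\int f^2$ by Lemmas \ref{test} and \ref{mass}. Hence, for a small $c_1\le c_0$ and all $b\ge1-c_1$,
\begin{equation}\label{Trho}
RT\rho^2\ge cb\int f^2 .
\end{equation}
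The trace inequality and \eqref{virial} give $R\rho^2\le C\int f^2$, so $T\ge cb$.

Set $t=(R^2-r^2)/(2R)$, so that $\frac12(R-r)\le t\le R-r$. Integrating $(rq)'=rB$ and using Lemma \ref{mass} with the Cauchy-Schwarz inequality, we find
\begin{equation}\label{qlin}
\Big|\frac rRq(r)-T+bt\Big|\le C\sqrt t .
\end{equation}
Suppose that $T$ is large. Since $b\le CT$, \eqref{qlin} gives $q\ge T/4$ on an interval $[R-c,R]$ of fixed length. There $(rf')'\ge\frac{T^2}{32}rf$, and $f'(R)=0$ implies $f(r)\ge\frac{T^2}{64}\rho(R-r)^2$. So $\int f^2\ge cRT^4\rho^2$, which by \eqref{Trho} bounds $T$. We conclude that $c\le T\le C$ and $b\le C$.

The bounds on $q$ in (i) and (ii) now follow from \eqref{qlin} for a large $L$, and so does $n=-\lim_{r\to0}rq>0$. The bounds on $f$ in (ii) follow from the Harnack inequality, after an even reflection at $r=R$. Near $R$ we have $|f'|\le C\rho(R-r)$ and $q\ge T-C\sqrt{R-r}$, which gives (iii).

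Fix $r_1\le R-L$ and let $\lambda=(R-r_1)/16\ge1$. On $(0,r_1]$ the function $y=f'/f$ satisfies
\[
y'+y^2+\frac yr\ge\frac{4\lambda^2R^2}{r^2}-1>\lambda^2+\frac\lambda r .
\]
As $y\to+\infty$ at $0$, there cannot be a first point at which $y=\lambda$. This completes (i). The estimates \eqref{norms} and \eqref{weights} are direct consequences of (i), (ii) and \eqref{virial}.
\end{proof}

We introduce the primitive $F$ of the current, its total value $I$, the energy scale $\sigma$ of one flux quantum, and the excess $\delta_n$:
\[
F(r)=\int_0^rqf^2\dd s=\kappa^2\big(B(r)-B(0)\big),\qquad I=F(R),\qquad\sigma=\min\Big(\frac{\rho^2}R,\frac{\kappa^2}{R^2}\Big),\qquad\delta_n=e(n)-e_* .
\]
Notice that $\sigma\le2\kappa^2\omega$.

\begin{lemma}\label{current}
Under the assumptions of Lemma \ref{edge},
\begin{equation}\label{shift}
e(n+k)\le e(n)-4\pi kI+Ck^2\sigma,\qquad\forall k\in\mathbb Z .
\end{equation}
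As a consequence, $\kappa^2|B(0)-b|=|I|\le\delta_n+C\sigma$.
\end{lemma}

\begin{proof}
For $s\in\{0,1\}$ consider the radial configuration $\big(fe^{i(n+k)\theta},A_n+skrR^{-2}e_\theta\big)$. The terms of its energy which are linear in $sk$ cancel by \eqref{ode}, so this energy equals
\[
e(n)-4\pi kI+k^2\int f^2\Big(\frac1r-\frac{sr}{R^2}\Big)^2+\frac{4\pi\kappa^2s^2k^2}{R^2}.
\]
By \eqref{weights} and \eqref{norms}, the integral is at most $C\rho^2/R$ if $s=0$, and at most $C\rho^2/R^3$ if $s=1$. This proves \eqref{shift}. Taking $k=\pm1$ we get the bound on $I$.
\end{proof}

The last lemma of this section is where the value $1$ of the critical field enters.

\begin{lemma}\label{cost}
If $n\ge1$ and $B(0)\ge1$, then $-\frac12f^2\le F\le\max(I,0)$ on $[0,R]$.
\end{lemma}

\begin{proof}
Let $G=F+\frac12f^2$. Then $G(0)=0$, $G'=fw$, and
\[
B-1+f^2=B(0)-1+\frac G{\kappa^2}+\Big(1-\frac1{2\kappa^2}\Big)f^2\ge\frac G{\kappa^2}.
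\]
Integrating \eqref{bog} twice we obtain $G(r)\ge\kappa^{-2}\int_0^rs\ln(r/s)f^2G\dd s$. Hence the negative part of $G$ satisfies $G^-(r)\le2R\int_0^rG^-\dd s$, and it vanishes by Gronwall's lemma. This is the lower bound. It implies $B\ge1-\frac1{2\kappa^2}>0$, so $rq$ increases from $-n<0$. Therefore $F'$ changes sign at most once, from negative to positive, and the upper bound follows.
\end{proof}

\section{Proof of Theorems \ref{th1}, \ref{th2} and \ref{th3}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{th1}]
Statement (i) follows from Lemma \ref{edge} (i) and (ii). Statement (ii) is Lemma \ref{current} with $\delta_n=0$. Finally,
\[
n-\tfrac12bR^2=\kappa^{-2}\int_0^R(F-I)r\dd r-Rq(R).
\]
Here $|I|\le C/R$, and $\int_0^R|F|r\dd r\le\int_0^RR(R-s)|q|f^2\dd s\le CR$ by \eqref{weights} and \eqref{norms}. This gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
For $\beta>0$ and a radial cutoff $\zeta$, the function $\varphi=\zeta e^{-\beta r^2/4}$ satisfies
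\begin{equation}\label{gauss}
\int_{\R^2}|\nabla\varphi|^2+\frac{\beta^2r^2}4\varphi^2=\beta\int_{\R^2}\varphi^2+\int_{\R^2}|\nabla\zeta|^2e^{-\beta r^2/2}.
\end{equation}
Suppose first that $b_0\le b\le1-c_1$, and let $A=\frac b2re_\theta$. By \eqref{gauss} with $\beta=b$, a small multiple of $\varphi$, supported in a disc of fixed radius, has energy at most $-c$. After a gauge transformation this disc can be centred anywhere. Placing $cR^2$ disjoint copies in $D$ we get $\min E\le-cR^2$, which is less than $e_*$ for $R$ large by Lemma \ref{mass}.

Now let $1-c_1\le b\le1$, and assume that a configuration \eqref{radial} is a global minimizer. By Lemma \ref{test}, Theorem \ref{th1} applies to it. In particular $\beta:=B(0)\in[\frac14,b+C\omega]$. On $(0,R/2]$ we have $q<0$ by Lemma \ref{edge}, hence $B\le\beta$. Also $B>0$ there. Indeed, beyond a point where $q<0$ and $B\le0$, both $B$ and $rq$ would keep decreasing, in contradiction with $B(R)=b$. Thus $0\le\alpha\le\beta r/2$ on $[0,R/2]$.

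Take $\zeta=1$ for $r\le R/2-1$ and $\zeta=0$ for $r\ge R/2$. The second variation of $E$ in the direction $(\varphi,0)$ is nonnegative, so \eqref{gauss} and Theorem \ref{th1} (i) give
\[
0\le\int|\nabla\varphi|^2+(\alpha^2-1+3f^2)\varphi^2\le\big(\beta-1+Ce^{-R^2/64}\big)\int\varphi^2 .
\]
Hence $b\ge1-C(\omega+e^{-R^2/64})$, and the theorem follows by enlarging $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3} (i)]
We begin with two lemmas. Given $\Lambda\ge0$, we say that $n$ is {\it $\Lambda$-admissible} if
\[
e(n)\le\tfrac12e_*<0\qquad\text{and}\qquad\delta_n\le\Lambda\sigma .
\]
In both lemmas we assume that $n$ is $\Lambda$-admissible, and that $R$ and $(b-1)/\omega$ exceed a constant depending on $\Lambda$. The constants $c,C$ may also depend on $\Lambda$, but $\ell$ does not. By Lemma \ref{current} we then have
\begin{equation}\label{adm}
|I|\le C\sigma\le C\rho^2/R,\qquad B(0)\ge1 .
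\end{equation}
We write an arbitrary configuration as $u=u_nv$, $A=A_n+a$. We set $j=\im(\bar v\nabla_av)$, $\LL=\{R-\ell<|x|<R\}$, and
\[
K=\rho^2\int_\LL|\nabla_av|^2,\qquad S=\int(|u|^2-f^2)^2,\qquad M=\kappa^2\int(\curl a)^2 .
\]

\begin{lemma}\label{split}
Let $\chi(r)$ be Lipschitz and nondecreasing, with $\chi=0$ on $[0,R-\ell]$ and $\chi(R)=1$. Then, with $c$ independent of $\chi$,
\begin{equation}\label{main}
E(u,A)-e(n)\ge c(K+S+M)-2IV_\chi,\qquad V_\chi:=\int\chi'\,(j+a)\cdot e_\theta .
\end{equation}
Moreover,
\begin{equation}\label{size}
c\rho^4R\le-e(n)\le C\rho^4R .
\end{equation}
\end{lemma}

\begin{proof}
Both sides of \eqref{main} are continuous in $H^1\times H^1$. By density we may therefore assume that $u$ and $a$ are smooth and that $u$ vanishes near the origin. We have
\[
|\nabla_Au|^2=f^2|\nabla_av|^2+(f'^2+q^2f^2)|v|^2+ff'\partial_r|v|^2-2qf^2j\cdot e_\theta .
\]
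Multiplying the first equation in \eqref{ode} by $f(|v|^2-1)$ and the second one by $a\cdot e_\theta$ gives
\begin{gather*}
\int(f'^2+q^2f^2)(|v|^2-1)+ff'\partial_r|v|^2=\int(f^2-f^4)(|v|^2-1),\\
\kappa^2\int(B-b)\curl a=-\int qf^2a\cdot e_\theta .
\end{gather*}
Hence the exact expansion
\begin{equation}\label{expand}
E(u,A)-e(n)=\int f^2|\nabla_av|^2-2\int F'\,(j+a)\cdot e_\theta+\tfrac12S+M .
\end{equation}
Let $\Phi=F-I\chi$, which vanishes at $R$, and let $p(X)=f^2|X|^2+4\Phi\im(\bar X_1X_2)$ for $X\in\mathbb C^2$. With $X=\nabla_av$ one has $\curl(j+a)=2\im(\bar X_1X_2)+(1-|v|^2)\curl a$. An integration by parts thus turns \eqref{expand} into
\begin{equation}\label{expand2}
E(u,A)-e(n)=\int p(\nabla_av)+\Big[2\int\Phi(1-|v|^2)\curl a+\tfrac12S+M\Big]-2IV_\chi .
\end{equation}

We claim that
\begin{equation}\label{Phi}
2|\Phi|\le f^2\ \text{ in }D,\qquad2|\Phi|\le f^2-c\rho^2\ \text{ in }\LL .
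\end{equation}
By Lemma \ref{cost}, $G=F+\frac12f^2\ge0$. Since $G'=fw\ge c\rho^2$ on $[R-2\ell,R]$, we have $G\ge c\rho^2$ in $\LL$. From above, $F\le0$ for $r\le R-L$ because $q<0$ there, while $F\le|I|$ and $f\ge c\rho$ for $r\ge R-L$. As $|I|\le C\rho^2/R$, the claim follows.

By \eqref{Phi}, $0\le p(X)\le2f^2|X|^2$ in $D$, and $p(X)\ge c\rho^2|X|^2$ in $\LL$. In addition,
\[
\Big|2\int\Phi(1-|v|^2)\curl a\Big|\le\frac{\sqrt{SM}}\kappa\le\frac1{\sqrt2\kappa_0}\Big(\frac12S+M\Big),
\]
so the bracket in \eqref{expand2} is at least $c(S+M)$. This proves \eqref{main}.

By Stokes' theorem,
\begin{equation}\label{flux}
\Big|\int_{|x|=r}a\cdot e_\theta\Big|\le\frac{CR}\kappa\sqrt M\le C\sqrt{M/\sigma}.
\end{equation}
For the normal state, \eqref{main} and the first inequality in \eqref{flux} give $-e(n)\ge c\int f^4+cM-C\rho^2\sqrt M\ge c\int f^4-C\rho^4$. Together with \eqref{virial} and \eqref{norms} this yields \eqref{size}.
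\end{proof}

The second lemma is needed only very close to $H_{c_3}$, where $\rho=O(1/R)$. Let
\[
Q(v)=\int|\nabla_{A_n}u|^2-(1-f^2)|u|^2,\qquad\text{so that}\qquad E(u,A_n)-e(n)=Q(v)+\tfrac12S .
\]
The last identity is the one used in \cite{CKS}. We expand $v=\sum_kv_k$ with $v_k=g_k(r)e^{ik\theta}$, so that $Q(v)=\sum_kQ(v_k)$, and set
\[
m_k=\frac1{|\LL|}\int_\LL|v_k|^2,\qquad m=\sum_km_k,\qquad m_\perp=m-m_0,\qquad N=\|u\|_{L^4(D)}^2 .
\]
If $A$ is in the Coulomb gauge then so is $a$, and by scaling from the unit disc
\begin{equation}\label{coulomb}
\|a\|_{L^4(D)}^2\le CRM,\qquad\int|a|^2|u|^2\le CRNM .
\end{equation}

\begin{lemma}\label{small}
There is an integer $k_0\le C$ such that:
\begin{itemize}
\item[(a)] If $|k|>k_0$, then $Q(v_k)\ge c\rho^2m_k/R$.
\item[(b)] If $|k|\le k_0$, $m_k>0$ and $Q(v_k)<\rho^2m_k$, then $e(n+k)\le e(n)+Q(v_k)/m_k+C\rho^4$.
\item[(c)] If $A$ is in the Coulomb gauge and $RN<c$, then
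\[
E(u,A)-e(n)\ge\frac12\sum_kQ(v_k)^++c(S+M)-C(\rho^4+\delta_n+\rho^2N)m_\perp .
\]
\end{itemize}
\end{lemma}

\begin{proof}
By density and Fatou's lemma we may again assume that $u$ is smooth and vanishes near the origin. Take $\chi$ affine on $[R-\ell,R]$, and let $P(v)=\int p(\nabla v)$. By rotation invariance $P(v)=\sum_kP(v_k)$. From \eqref{expand2} with $a=0$ we get
\[
|Q(v_k)-P(v_k)|=2|I|\int\chi'\frac{|k|}r|v_k|^2\le C|k|\frac{\rho^2m_k}R,\qquad P(v_k)\ge ck^2\frac{\rho^2m_k}R .
\]
This proves (a). It also shows that $Q(v_k)\ge0$ if $k=0$ or $m_k=0$, and that
\begin{equation}\label{PQ}
P(v)\le2Q(v)+C\rho^2m_\perp/R .
\end{equation}

To prove (b), let $g=|g_k|/\sqrt{m_k}$, $\varphi=f(g-1)$ and $Y=\int f^2g'^2$. An integration by parts and the second bound in \eqref{weights} give the Hardy inequality $\int f^2(g-g(R))^2\le CY$. Since $g^2$ has mean $1$ on $\LL$, we deduce that $\rho^2R(g(R)-1)^2\le CY$, and therefore $\int\varphi^2\le CY$. By \eqref{ode}, $Y=\int\varphi'^2+(q^2-1+f^2)\varphi^2$. Hence
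\[
\int\varphi'^2+(1+q^2)\varphi^2\le CY .
\]
On the other hand, by \eqref{expand},
\[
Y+\int\Big(\frac{k^2}{r^2}-\frac{2kq}r\Big)(f+\varphi)^2=Q(ge^{ik\theta})\le\frac{Q(v_k)}{m_k}<\rho^2 .
\]
As $|q|/r\le C(1+q^2)/R$ by \eqref{weights}, we obtain $Y\le C\rho^2+CY/R$, that is $Y\le C\rho^2$. The Sobolev inequality now gives $\int(2f\varphi+\varphi^2)^2\le C\rho^4$. So the radial configuration $(fge^{i(n+k)\theta},A_n)$ has energy at most $e(n)+Q(v_k)/m_k+C\rho^4$, which is (b).

Since $e(n+k)\ge e(n)-\delta_n$, statements (a) and (b) imply
\begin{equation}\label{neg}
\sum_kQ(v_k)^-\le C(\rho^4+\delta_n)m_\perp .
\end{equation}
To prove (c) we return to \eqref{expand2}. As $0\le p(X)\le2f^2|X|^2$, \eqref{coulomb} gives
\[
\int p(\nabla_av)\ge(1-\eta)P(v)-C\eta^{-1}RNM,\qquad\forall\eta\in(0,1).
\]
Moreover $j+a=\im(\bar v\nabla v)+(1-|v|^2)a$, and
\[
|I|\int\chi'\big|1-|v|^2\big||a|\le\frac CR\sqrt S\,|\LL|^{1/4}\|a\|_{L^4(D)}\le CR^{-1/4}\sqrt{SM}.
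\]
Choose $\eta=C'RN$ with $C'$ large. We may assume $N>0$, and the hypothesis ensures that $\eta\le\frac14$. Then
\[
E(u,A)-e(n)\ge Q(v)-\eta P(v)+c(S+M),
\]
and (c) follows from \eqref{PQ} and \eqref{neg}.
\end{proof}

We now show that, if $e_*<0$ and both $R$ and $(b-1)/\omega$ are large, every global minimizer is gauge equivalent to one of the $(u_n,A_n)$. Since these were chosen arbitrarily among the minimizers for $e(n)$, this also proves uniqueness for a given degree.

Suppose by contradiction that there is a sequence of parameters with $e_*<0$, $R\to\infty$ and $(b-1)/\omega\to\infty$, and of global minimizers $(u,A)$ in the Coulomb gauge, none of which is equivalent to any $(u_n,A_n)$. We omit the index of the sequence and pass to subsequences freely. Constants may now depend on the sequence, but not on the index. For each fixed $\Lambda$ the two lemmas apply eventually. Choose $n$ with $e(n)=e_*$, which is $0$-admissible. We may assume that
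\[
\text{either}\quad\rho R\to\infty\quad\text{(case A)},\qquad\text{or}\quad\rho R\le C\quad\text{(case B)}.
\]

{\it Step 1: a priori bounds.} Take $\chi$ affine on $[R-\ell,R]$. By \eqref{flux} and the Cauchy-Schwarz inequality, $|V_\chi|\le C\sigma^{-1/2}(\sqrt{mK}+\sqrt M)$. Let $\bar S=S/(\rho^4R)$. Since $E(u,A)\le e(n)$, \eqref{main} and \eqref{adm} give the first of the estimates
\begin{equation}\label{apriori}
K+S+M\le C\sigma(1+m),\qquad m\le C(1+\bar S^{1/2}),\qquad N\le C\rho^2\sqrt R\,(1+\bar S^{1/2}).
\end{equation}
The other two follow from the definition of $S$. In particular $\bar S\le C(\rho R)^{-2}(1+\bar S^{1/2})$. In case A this shows that $\bar S\to0$.

In case B it shows that $\bar S\le C(\rho R)^{-4}$, hence $N\le CR^{-3/2}$. Thus Lemma \ref{small} (c) applies, with $\delta_n=0$, and by \eqref{apriori} it gives $\sum_kQ(v_k)^++S\le C\rho^4\sqrt R\,(1+\bar S)$. Therefore $\bar S\le CR^{-1/2}$ and
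\begin{equation}\label{caseB}
\sum_kQ(v_k)^+\le C\rho^4\sqrt R,\qquad N\le C\rho^2\sqrt R\qquad\text{in case B}.
\end{equation}
In both cases we have obtained $\bar S\to0$, $m\le C$ and $K+M\le C\sigma$.

{\it Step 2: the winding number.} We claim that there are an integer $d$ and a set $\Sigma\subset(R-\ell,R)$ of measure at least $c$ such that
\begin{gather}
|v|\ge\tfrac12\ \text{ and $v$ has degree $d$ on the circle }|x|=r,\qquad\forall r\in\Sigma,\label{circles}\\
\delta_{n+d}\le C\sigma\ \text{ in case A},\qquad\delta_{n+d}\le C\rho^4\sqrt R\ \text{ in case B}.\label{excess}
\end{gather}

In case A, by Chebyshev's inequality, half of the radii $r\in(R-\ell,R)$ satisfy
\[
\int_{|x|=r}|\nabla_av|^2\le\frac CR,\qquad\int_{|x|=r}(1-|v|)^2\le C\bar SR .
\]
Since $|\nabla|v||\le|\nabla_av|$, on these circles $\max(1-|v|)^2\le C(\bar S+\bar S^{1/2})\to0$. The degree is given by
\begin{equation}\label{degree}
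2\pi\deg(v,\{|x|=r\})=\int_{|x|=r}\Big(\frac j{|v|^2}+a\Big)\cdot e_\theta ,
\end{equation}
and it is bounded, by the Cauchy-Schwarz inequality and \eqref{flux}. So one bounded value $d$ is taken on a set of radii of measure at least $c$. The bound \eqref{excess} follows from \eqref{shift} and \eqref{adm}.

In case B, \eqref{coulomb} gives
\begin{equation}\label{grad}
\rho^2\int_\LL|\nabla v|^2\le2K+CRNM ,
\end{equation}
and the right hand side is at most $C\rho^2/R$. Regard $v$ as a function of $(t,\theta)=(R-r,\theta)$ on the fixed cylinder $(0,\ell)\times S^1$. It is bounded in $H^1$, and $\partial_tv\to0$ in $L^2$. So it converges in $L^2$ to a function $v_\infty(\theta)$, and $|v_\infty|=1$ because $\bar S\to0$. By Lemma \ref{small} (a) and \eqref{caseB},
\[
\sum_{|k|>k_0}m_k\le C\rho^2R^{3/2}\to0 .
\]
Thus $v_\infty$ is a trigonometric polynomial of modulus one, and hence a unimodular multiple of $e^{id\theta}$ with $|d|\le k_0$. For half of the values of $t$, $v(t,\cdot)$ is bounded in $H^1(S^1)$ and is $o(1)$ close to $v_\infty$ in $L^2(S^1)$, hence uniformly close. This gives \eqref{circles}. As $m_d\to1$, Lemma \ref{small} (b) and \eqref{caseB} give \eqref{excess}.

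{\it Step 3: change of the reference vortex.} In both cases \eqref{excess} implies that $\delta_{n+d}\le C\sigma$ and $\delta_{n+d}=o(\rho^4R)$. By \eqref{size} we have $e(n+d)\le\frac12e_*\le-c\rho^4R$, so Lemma \ref{edge} applies to $n+d$. Let $\tilde\rho$ be the boundary value of $|u_{n+d}|$. From \eqref{virial} and \eqref{norms} we get $\tilde\rho\ge c\rho$. Hence $n+d$ is $\Lambda$-admissible for some fixed $\Lambda$. Then \eqref{size}, applied to $n+d$ and to $n$, gives $\tilde\rho\le C\rho$.

From now on we write $n$ for $n+d$, and all the notation refers to this new vortex. We remain in the same case A or B, and still $E(u,A)\le e(n)$. By \eqref{circles} and Lemma \ref{edge} (ii), for $r\in\Sigma$ the new function $v$ satisfies $|v|\ge c$ and has degree zero on $|x|=r$. In case B we also have $\delta_n+\rho^2N\le C\rho^4\sqrt R$.

{\it Step 4: conclusion.} We apply \eqref{main} with $\chi'=\mathbf 1_\Sigma/|\Sigma|$. By \eqref{degree} the term $V_\chi$ is now quadratic:
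\[
|V_\chi|=\Big|\int\chi'\big(1-|v|^{-2}\big)j\cdot e_\theta\Big|\le C\int_\LL\big|1-|v|^2\big||\nabla_av|\le C\rho^{-3}\sqrt{SK}.
\]
Therefore
\begin{equation}\label{final}
K+S+M\le\frac C{\rho R}\sqrt{SK}.
\end{equation}
In case A this forces $K=S=M=0$ for $R$ large.

In case B, \eqref{final} gives $K\le CS/(\rho R)^2$. By the Poincar\'e inequality on circles and \eqref{grad},
\[
m_\perp\le CR\int_\LL|\nabla v|^2\le C\Big(\frac S{\rho^4R}+R^{5/2}M\Big).
\]
Inserting this in Lemma \ref{small} (c) we find
\[
S+M\le C\rho^4\sqrt R\,m_\perp\le C\big(R^{-1/2}S+R^{-1}M\big),
\]
so again $K=S=M=0$.

Consequently $a=0$, $|u|=f$, and $v$ is equal to a unimodular constant $z$ in $\LL$. The function $u-zu_n$ solves the linear equation $-\nabla_{A_n}^2\psi=(1-f^2)\psi$ and vanishes in $\LL$. Its Fourier coefficients solve linear ordinary differential equations, so it vanishes in $D$. Thus $(u,A)=(zu_n,A_n)$, which is the desired contradiction.
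\end{proof}

\begin{proof}[Proof of Theorem \ref{th3} (ii)]
Since $e_*=0$ and $b\geq1$, Lemma \ref{test} shows that $b>1+c_0$. Let
\[
E^\tau(u,A)=E(u,A)-(\tau-1)\int|u|^2,
\]
and let $e_*(\tau)$ be the infimum of $E^\tau$ over radial configurations. For $\tau\ge1$, the substitution $u=\sqrt\tau\,\tilde u(\sqrt\tau x)$, $A=\sqrt\tau\,\tilde A(\sqrt\tau x)$ transforms $E^\tau$ into $\tau$ times the energy \eqref{energy} with parameters $\kappa$, $\sqrt\tau R$ and $b/\tau$.

The function $e_*(\tau)$ is finite, concave and nonincreasing on $\R$. It vanishes at $\tau=1$, and it is negative at $\tau=b/(1+c_0)$ by Lemma \ref{test}. Let $\tau_0\ge1$ be its largest zero. For $\tau$ slightly larger than $\tau_0$ we have $b/\tau\ge1+c_0$, so part (i) applies to $E^\tau$ if $R_0$ is large. Hence $\min E^\tau=e_*(\tau)$. By \eqref{norms} and \eqref{size}, the modulus $f_\tau$ of a radial minimizer of $E^\tau$ satisfies
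\[
\int f_\tau^4\le C|e_*(\tau)|\to0\qquad\text{as }\tau\downarrow\tau_0 .
\]
Let $(u,A)$ be a global minimizer of $E$. Since $E(u,A)\le0$, and $E\ge0$ on radial configurations,
\[
-(\tau-1)\int f_\tau^2\le e_*(\tau)\le E^\tau(u,A)\le-(\tau-1)\int|u|^2 .
\]
Thus $\int|u|^2\le\int f_\tau^2\to0$. We conclude that $u=0$, and then $\curl A=b$.
\end{proof}

\end{document}
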